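\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.08in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\KL}{KL}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\title[Growth of complex multilinear BH constants]
{An $\exp(C\sqrt{\log m\log\log m})$ Bound for Complex Multilinear
Bohnenblust--Hille Constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the optimal constant in the complex $m$-linear
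Bohnenblust--Hille inequality is at most $\exp(C\sqrt{\log m\log\log m})$.
The same bound holds for all polynomials of degree at most $m$ on the polydisc
that are affine in each variable. Classical degree reduction loses a fixed
factor whenever the degree is halved. Our argument performs about
$\sqrt{\log m\log\log m}$ halvings for the price of a power of $\log m$, by
combining an entropy formulation of the inequality with a transport map and
subharmonicity. For very small coefficients the constant is polylogarithmic.
As an application, the multilinear Sidon constants are determined in every
dimension up to the same factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In their solution of Bohr's absolute convergence problem for Dirichlet series,
Bohnenblust and Hille \cite{BH} showed that every complex $m$-linear form
$\mathcal T$ on $(\ell_\infty^n)^m$ satisfies
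\[
 \Bigl(\sum_{j_1,\ldots,j_m}|\mathcal T(e_{j_1},\ldots,e_{j_m})|^{q_m}\Bigr)^{1/q_m}
 \le B_m^{\mathrm{mult}}\|\mathcal T\|,
 \qquad q_m:=\frac{2m}{m+1},
\]
with an optimal constant $B_m^{\mathrm{mult}}$ that does not depend on $n$.
Let $D_m$ be the corresponding constant for $m$-homogeneous polynomials on the
polydisc. Applications depend on the growth of these constants, and
Pellegrino and Teixeira \cite{PT18} conjectured that the multilinear ones are
bounded.

For polynomials, the exponential bound of \cite{DFOOS} was followed by the
subexponential bound of \cite{BPS}. Recently Pellegrino and Teixeira proved
\begin{equation}\label{eq:PT}
 D_m\le Cm^5
\end{equation}
\cite[Theorem~A]{PT}, and refined this in their appendix to
$D_m\le\sqrt m\exp(C\sqrt{\log m}\log\log m)$. For multilinear forms, the best
estimate we have found in the literature is
\[
 B_m^{\mathrm{mult}}\le Cm^{(1-\gamma)/2}=Cm^{0.211\ldots},
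\]
where $\gamma$ is Euler's constant \cite[Corollary~3.2]{BPS}. A power of $m$ is
the natural outcome of these arguments: there are $\log_2m$ dyadic ranges of
degrees, and each costs a fixed factor.

Our main theorem replaces $\log m$, in the logarithm of the bound, by
essentially its square root. A polynomial is \emph{multi-affine} if it has the form
\[
 f(z)=\sum_{s\subset[N]}\widehat f(s)z^s,\qquad z^s:=\prod_{l\in s}z_l.
\]
Let $M_m$ be the least constant such that
$\|\widehat f\|_{q_m}\le M_m\|f\|_\infty$ for all $N$ and all multi-affine $f$
of degree at most $m$, the supremum being taken on the polydisc. An $m$-linear
form is a multi-affine polynomial, and homogenization preserves both norms.
Hence $B_m^{\mathrm{mult}}\le M_m\le D_m$.

\begin{mainthm}\label{thm:A}
There is an absolute constant $C$ such that
\[
 B_m^{\mathrm{mult}}\le M_m\le\exp\bigl(C\sqrt{\log m\,\log\log m}\bigr)
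 \qquad(m\ge3).
\]
\end{mainthm}

The smallest coefficients obey a stronger estimate, which is also one of the two
parts of the proof.

\begin{mainthm}\label{thm:B}
Let $m\ge3$, and let $f$ be multi-affine of degree at most $m$ with
$\|f\|_\infty\le1$. Then
\[
 \sum_{s:\ |\widehat f(s)|^{2/(m+1)}\le\exp(-\log^3m)}|\widehat f(s)|^{q_m}
 \le(\log m)^C.
\]
\end{mainthm}

For the application, let $S^{\mathrm{mult}}_{m,n}$ be the least constant such that
the sum of the moduli of the coefficients of every complex $m$-linear form
$\mathcal T$ on $(\ell_\infty^n)^m$ is at most
$S^{\mathrm{mult}}_{m,n}\|\mathcal T\|$.

\begin{mainthm}\label{thm:C}
For all $m\ge3$ and $n\ge1$,
\[
 1\le\frac{S^{\mathrm{mult}}_{m,n}}{n^{(m-1)/2}}
 \le\exp\bigl(C\sqrt{\log m\,\log\log m}\bigr).
\]
If $\log n\ge3\log^3m$, the upper bound may be replaced by $(\log m)^C$.
\end{mainthm}

We do not settle the boundedness conjecture. Nor does Theorem~\ref{thm:A} cover
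$D_m$ or real scalars, because Lemma~\ref{lem:survival} uses both the complex
structure and the absence of repeated variables.

In entropy form, the inequality says that a random monomial $S$, drawn from a
part of $f$ with squared $L^2$-norm $w$, has entropy at most about
$m\log(1/w)$. Discarding a random half of the coordinates does not decrease
entropy per unit degree. The loss occurs when values $X$ are substituted for
the discarded coordinates, since $X$ carries information about $S$. Three
ingredients control this information.

\begin{itemize}[leftmargin=*,itemsep=0.5em]
\item \textbf{A small deformation removes the information.}
We choose the values one at a time, conditionally on the part of $S$ that is
still present. If a coordinate is unlikely to belong to $S$, its value is almost
uniform, and a tiny rotation makes it exactly uniform. These rotations give a
path $Y^\lambda$ with $Y^1=X$ which reveals little near $\lambda=0$. The
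logarithm of the modulus of a coefficient is subharmonic in $\lambda$ and is
controlled on a very large disc. Thus the estimate near $\lambda=0$ extends to
$\lambda=1$, and one such extension covers many halvings.

\item \textbf{Predictable coordinates are fixed first.}
The deformation does not apply to \emph{exceptional} coordinates, whose
conditional probability of belonging to $S$ is not tiny. Those that can be
predicted from a small sample of $S$ are fixed in advance. They are then paid for
once in a long block of halvings, and not at each halving.

\item \textbf{Substitution cannot reveal everything.}
For multi-affine polynomials on the torus, a fixed proportion of the entropy
survives the substitution of any number of variables. Together with a
telescoping argument, this shows that few new exceptional coordinates appear.
\end{itemize}

Random splitting of whole coordinates is taken from \cite{PT}, and the halving
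inequality is the entropy counterpart of Blei's inequality \cite{Blei}.
Restriction arguments for the Fourier entropy of Boolean functions appear in
\cite{KKLMS} and, one coordinate at a time, in \cite{Han}. Our deformation
interpolates a Knothe map \cite{Knothe}. The idea of rescaling an adapted drift,
which underlies Lemma~\ref{lem:survival}, is due to Eldan and Lee \cite{EL} in
Gaussian space. For the completely bounded norm, the multilinear constant is one
\cite{ADGP}. Polynomial bounds on the Boolean cube are proved in the recent
preprints \cite{Iv,STV,BNPR}.

\medskip
\noindent\textbf{Notation and conventions.}
Throughout,
\[
 L:=\log m,\qquad \Delta:=\sqrt{L\log L},\qquad \lambda_0:=L^{-4}.
\]
The letter $C$ denotes absolute constants that may change from line to line. In
proving the theorems we may assume that $m$ is large, by \eqref{eq:PT}. Points of
the torus are written as angles, with normalized Haar measure. A homogeneous
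component of $f$, with respect to any set of variables, is an average of rotations
of $f$ with unimodular weights, so its norm is at most $\|f\|_\infty$. The same
bound holds for Fej\'er means. When $\|f\|_\infty\le1$ and $\widehat f(s)\ne0$, put
\begin{equation}\label{eq:height}
 t(s):=\frac2{m+1}\log\frac1{|\widehat f(s)|},
 \qquad\text{so that}\qquad
 |\widehat f(s)|^{q_m}=\e^{t(s)}|\widehat f(s)|^2.
\end{equation}

\section{Degree reduction in entropy form}

\subsection{Entropy inequalities}

We write $H$ for Shannon entropy and $\KL$ for relative entropy; see
\cite[Chapter~4]{BLM}. Reference measures may have mass less than one, in which
case $\KL$ is still nonnegative. Besides the chain rule and data processing, we use
three facts. In each of them, $\F$ denotes the data on which we condition.

\emph{Gibbs' inequality.} If $\gamma(\cdot\mid\F)\ge0$ has sum at most one, then
$H(T\mid\F)\le\E\log(1/\gamma(T\mid\F))$. In particular, if $T\subset V$ and $\F$
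determines $V$, then
\begin{equation}\label{eq:container}
 H(T\mid\F)\le b\,\E|T|+\e^{-b}\,\E|V|\qquad(b\ge0).
\end{equation}

\emph{The variational inequality.} One has
$\int\phi\,d\nu\le\KL(\nu\|\mu)+\log\int\e^\phi d\mu$.

\emph{Halving.} Let $T\subset A$, where $\F$ determines $A$. Suppose that the law of
$A'\subset A$, given $(T,\F)$, is invariant under $A'\mapsto A\setminus A'$.
Subadditivity gives
\begin{equation}\label{eq:halving}
 H(T\cap A'\mid\F,A')\ge\tfrac12H(T\mid\F,A').
\end{equation}

\subsection{Weighted samples and a quasipolynomial bound}

Let $(\Omega,Q)$ be a probability space and let $(f_\omega)$ be a measurable
family of multi-affine polynomials, in variables indexed by subsets of $[N]$,
with $\|f_\omega\|_\infty\le1$. A random pair $(\omega,S)$ is a \emph{sample with
weight $\xi$}, where $\xi\ge0$ is a random variable, if
\begin{equation}\label{eq:sample}
 \E\bigl[\e^{-\xi}\phi(\omega,S)\bigr]
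 \le\int\sum_s\phi(\omega,s)|\widehat{f_\omega}(s)|^2\,dQ(\omega)
 \qquad\text{for all }\phi\ge0.
\end{equation}
By Jensen's inequality, the relative entropy of the law of $(\omega,S)$ with
respect to the measure on the right is at most $\E\xi$.

\begin{lemma}\label{lem:rough}
Let $(\omega,S)$ be a sample with weight $\xi$, let $|S|\le k$ with $k\ge1$, and
let $T$ be any random subset of $S$. With the convention $\infty\cdot0=0$,
\[
 H(T\mid\omega)\le\E\bigl[\xi|T|\bigr]+Ck\log^2(2k).
\]
\end{lemma}

\begin{proof}
Let $\Gamma(k)$ be the least admissible additive constant. If $k=1$, use
$\sum_{|s|=1}|\widehat{f_\omega}(s)|\le1$. Gibbs' inequality and $x\le\e^x$ give
\[
 H(T\mid\omega)\le\log2+\E[\xi|T|]
 +\E\bigl[\one_{|S|=1}\e^{-\xi}/|\widehat{f_\omega}(S)|\bigr],
\]
and the last term is at most one by \eqref{eq:sample}. Thus $\Gamma(1)\le2$.

Let $k$ be even. Replace $f_\omega$ by its part of degree at most $k$, divided by
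$k+1$. Given everything else, choose $A\subset[N]$ uniformly among the sets that
split $S$ as evenly as possible. Its law is at most $k+1$ times the uniform law.
Let $g$ be the coefficient of $z^{S\cap A}$ in the expansion of $f_\omega$ in the
variables of $A$. Choose $X\in\T^{A^c}$ with density $|g|^2/\|g\|_2^2$, or uniformly
if $g=0$. By Parseval's identity, $((\omega,A,X),S\cap A)$ is a sample for the
polynomials $f_\omega(X,\cdot)$, with weight $\xi+3\log(k+1)$.

By hypercontractivity \cite{Weissler}, the density of $X$ has relative entropy at
most $\log(\|g\|_4^4/\|g\|_2^4)\le Ck$. Hence \eqref{eq:halving} gives
\[
 H(T\mid\omega)\le2H(T\cap A\mid\omega,A,X)+Ck.
\]
Since $2\E[\xi|T\cap A|]=\E[\xi|T|]$, we obtain
$\Gamma(k)\le2\Gamma(k/2)+Ck\log(k+1)$. Iterate along powers of two.
\end{proof}

\subsection{Fixing one coordinate at a time}

Let $(\omega,S)$ be a sample, let $l$ be one of the variables, and put
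$\sigma_l:=\one_{l\in S}$. Let $u$ and $v$ be the coefficients of $f_\omega$ at
$S\setminus\{l\}$ and $S\cup\{l\}$. Set
\[
 p_l:=\frac{|v|^2}{|u|^2+|v|^2},\qquad
 \rho_l(\theta):=\frac{|u+v\e^{i\theta}|^2}{|u|^2+|v|^2}
 =1+2\sqrt{p_l(1-p_l)}\cos(\theta-\theta_l).
\]
To \emph{fix} $l$ is to draw $X_l$ with density $\rho_l$, substitute
$z_l=\e^{iX_l}$, and remove $l$ from the sample. When several coordinates are fixed
in succession, a quantity attached to $l$ is \emph{predictable} if it depends only on
$\omega$, the values already drawn, and the part of $S$ that remains after $l$ is
removed. For example, $p_l$ is predictable.

In each application we call $l$ \emph{exceptional} if $p_l$ exceeds a specified
threshold smaller than $1/4$. Put
\begin{equation}\label{eq:deformation}
 Y_l^\lambda:=X_l+(1-\lambda)d_l,\qquad
 d_l:=\begin{cases}
 0,&l\text{ exceptional},\\
 2\sqrt{p_l(1-p_l)}\sin(X_l-\theta_l),&\text{otherwise}.
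 \end{cases}
\end{equation}
The procedure always continues with $X_l$. The deformed values are used only in
the estimates.

\begin{lemma}\label{lem:fix}
Let $K=K(\omega)$ be a set of variables, possibly empty. Fix successively a list of
variables outside $K$, the list being determined by $(\omega,S\cap K)$. Let $S'$ be
the remaining part of $S$. Sums and products over $l$ run over the list.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Let $\chi_l(0),\chi_l(1)\ge0$ be predictable, with
$(1-p_l)\chi_l(0)+p_l\chi_l(1)\le1$. Then, for $\phi\ge0$,
\[
 \E\Bigl[\e^{-\xi}\phi(\omega,S',X)\prod_l\chi_l(\sigma_l)\Bigr]
 \le\int\sum_{s'}\int\phi(\omega,s',x)
 \bigl|\widehat{f_\omega(x,\cdot)}(s')\bigr|^2\,dx\,dQ(\omega),
\]
where the substituted variables are those determined by $(\omega,s'\cap K)$. The
measure on the right has mass at most one.

\item For predictable $b_l\in[0,1]$,
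\[
 \E\sum_lb_lp_l\le2\E\sum_lb_l\sigma_l+2\E\xi.
\]

\item Let $T$ and $\F$ be given before the values are drawn, and let $\F$ determine
the list. For $0\le\lambda\le1$,
\[
 H(T\mid\F)-H(T\mid\F,Y^\lambda)
 \le2\E\sum_{l\text{ exceptional}}p_l+2\lambda\E\sum_lp_l.
\]
The right side also bounds the mean relative entropy of $Y^\lambda$, given $\F$,
with respect to Haar measure.

\item Let $\F$ be as in \textup{(c)}. Suppose that it also determines $\omega$, a set
$U$ containing the list, and $S\setminus U$. For predictable $\pi_l\in[0,1]$,
\[
 H(S\cap U\mid\F)\le H(S'\cap U\mid\F,X)
 +\E\sum_l\Bigl(\sigma_l\log\frac4{\pi_l+p_l}+\pi_l+3p_l\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), work separately for each value of $S\cap K$. One step replaces the masses
$|u|^2$ and $|v|^2$ by
\[
 \bigl(|u|^2\chi_l(0)+|v|^2\chi_l(1)\bigr)\rho_l(\theta)\le|u+v\e^{i\theta}|^2,
\]
and $u+v\e^{i\theta}$ is the new coefficient. Induction and Parseval's identity
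prove (a). The factors
\begin{equation}\label{eq:factor}
 \chi_l(\sigma)=\exp\bigl(b_l(p_l/2-\sigma)\bigr),\qquad 0\le b_l\le1,
\end{equation}
are admissible because $1-\e^{-b}\ge b/2$ on $[0,1]$. With $\phi=1$, Jensen's
inequality gives (b).

Given the entire past, $X_l$ has relative entropy
$\int\rho_l\log\rho_l\le\int\rho_l^2-1\le2p_l$. If $l$ is not exceptional,
$X_l\mapsto Y_l^\lambda$ is a diffeomorphism of the circle with derivative
$\lambda+(1-\lambda)\rho_l\ge\rho_l^{1-\lambda}$. The relative entropy of
$Y_l^\lambda$ is therefore
\[
 \int\rho_l\log\frac{\rho_l}{\lambda+(1-\lambda)\rho_l}\le2\lambda p_l.
\]
The chain rule and convexity prove (c).

For (d), at each step split off the entropy of $\sigma_l$ given the rest of the
sample. Bound it by Gibbs' inequality, assigning probability $(\pi_l+p_l)/4$ to
$\sigma_l=1$. Then condition on $X_l$, at a cost of at most $2\E p_l$.
\end{proof}

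\section{Two subharmonic estimates}

\subsection{Extension from a short interval}

\begin{lemma}\label{lem:extension}
There is a probability measure $\mathfrak h$ on $[0,\lambda_0]$, depending only on
$\lambda_0$, with the following property. Let $\psi$ be subharmonic on $\C$, with
$\e^\psi$ continuous. If $\psi(\lambda)\le a$ for $|\lambda|\le\varrho$, where
$\varrho\ge(4/\lambda_0)^{18}$, then
\[
 -\int\psi\,d\mathfrak h
 \le-\psi(1)+\frac{18\log(4/\lambda_0)}{\log\varrho}\bigl(a-\psi(1)\bigr).
\]
\end{lemma}

\begin{proof}
The map $\lambda(\zeta)=\lambda_0(\zeta+\zeta^{-1}+2)/4$ sends the unit circle onto
$[0,\lambda_0]$ and the annulus $1\le|\zeta|\le\varrho$ into
$\{|\lambda|\le\varrho\}$. It sends some $\zeta_1\in[2,4/\lambda_0]$ to $1$. For
$M>0$, the function $v=\min\{a-\psi\circ\lambda,M\}$ is continuous, nonnegative and
superharmonic on the annulus. Let $h$ be the bounded harmonic function on
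$\{|\zeta|>1\}$ that agrees with $v$ on the unit circle. Harnack's inequality gives
$h(\infty)/3\le h\le3h(\infty)$ for $|\zeta|\ge2$, so $h\le9h(\zeta_1)$ on the outer
circle. By the minimum principle,
\[
 v(\zeta_1)\ge h(\zeta_1)\Bigl(1-\frac{9\log\zeta_1}{\log\varrho}\Bigr).
\]
Let $\mathfrak h$ be the image under $\lambda$ of the harmonic measure of
$\{|\zeta|>1\}$ at $\zeta_1$. Use $(1-x)^{-1}\le1+2x$ for $0\le x\le1/2$, and let
$M\to\infty$.
\end{proof}

\subsection{Survival of entropy}

The next lemma says that the modulus of a multi-affine polynomial on the torus
cannot resemble the indicator of a small set. On the Boolean cube the statement is
false, as the indicator of a subcube shows.

\begin{lemma}\label{lem:survival}
There is an absolute constant $\kappa\in(0,1)$ with the following property. Let
$G\ne0$ be a multi-affine polynomial with values in a Hilbert space, and suppose
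that $F:=\|G\|^2\le1$ on $\T^n$. Put $\overline F=\int F$ and
$d\mu=F\,dx/\overline F$. Every probability measure $\nu$ on $\T^n$ satisfies
\[
 \int\log\frac1F\,d\nu\ge\kappa\log\frac1{\overline F}-2\KL(\nu\|\mu).
\]
\end{lemma}

\begin{proof}
Put $h=\log(1/\overline F)$ and $\delta=\KL(\nu\|\mu)$. We may assume $h>0$ and
$\delta<\infty$. Under $\mu$, the density of $x_l$ given the preceding coordinates
has the form $\rho_l=1+2\beta_l\cos(x_l-\theta_l)$, with $0\le\beta_l\le1/2$.
Moreover $\prod_l\rho_l=F/\overline F\le\e^h$. For $\lambda\in\C$, set
\[
 y_l^\lambda=x_l+2(1-\lambda)\beta_l\sin(x_l-\theta_l),\qquad
 \Psi(\lambda)=\int\log\|G(\e^{iy^\lambda})\|^2\,d\nu.
\]
Then $\Psi$ is subharmonic, and $\Psi\le0$ on the real axis.

\smallskip\noindent\emph{Step 1: real parameters.}
For $0\le\lambda\le1$, the triangular bijection $x\mapsto y^\lambda$ has Jacobian at
least $\prod_l\rho_l^{1-\lambda}$. Changing variables one at a time gives
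$\int F(y^\lambda)\,d\mu\le\e^{\lambda h}\overline F$. By the variational inequality,
\begin{equation}\label{eq:real}
 \Psi(\lambda)\le\delta-(1-\lambda)h\qquad(0\le\lambda\le1).
\end{equation}

\smallskip\noindent\emph{Step 2: complex parameters.}
Let $|\lambda-1|\le1$. Substitute $z_l=\e^{iy_l^\lambda}$ successively in $G$. The
$l$th substitution multiplies the squared $L^2$-norm in the remaining variables by
a factor
\[
 W=1+p(|z_l|^2-1)+2\operatorname{Re}(bz_l),
\]
where $p\in[0,1]$ and $|b|\le1/2$ depend only on the preceding coordinates. Let
$\E_l$ denote integration in $x_l$ against $\rho_l$. We have
\[
 \E_l|z_l|^2=1+O(\beta_l^2),\qquad \E_lz_l=O(\beta_l),\qquad
 W-1=2\operatorname{Re}(b\e^{ix_l})+O(\beta_l).
\]
The first relation uses $\E_l\sin(x_l-\theta_l)=0$. Consequently,
\[
 \E_l(W-1)\le C\beta_l^2+C\beta_l|b|,\qquad
 \E_l(W-1)^2\ge|b|^2-C\beta_l^2.
\]
Since $0\le W\le C$, we have $\sqrt W\le1+(W-1)/2-(W-1)^2/C$. Completing the square
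in $|b|$ gives $\E_l\sqrt W\le1+C\beta_l^2$. The same elementary inequality gives
$\E_l\rho_l^{-1/2}=\int\sqrt{\rho_l}\le1-\beta_l^2/C$. With $B=\sum_l\beta_l^2$, it
follows that
\[
 \int\|G(\e^{iy^\lambda})\|\e^{-CB}\,d\mu\le1,\qquad
 \int\e^{B/C}\,d\mu\le\e^{h/2}.
\]
Two applications of the variational inequality yield $\Psi(\lambda)\le C(h+\delta)$.

\smallskip\noindent\emph{Step 3: the corner at $\lambda=1$.}
The subharmonic function $u(\zeta)=(\Psi(1+\zeta)-2\delta)/(h+\delta)$ is at most $C$
on the unit disc. By \eqref{eq:real} and the bound $\Psi\le0$, it is at most
$\min\{\zeta,0\}$ on $[-1,1]$. The harmonic function
$\pi^{-1}\operatorname{Im}(\zeta\log\zeta)$ on the upper half-disc has exactly these
boundary values on $[-1,1]$. For $|\zeta|\le1/2$, the harmonic measure of the
semicircle is $O(|\zeta|)$. Applying the maximum principle in both half-discs, we get
\[
 u(\zeta)\le\pi^{-1}|\operatorname{Im}\zeta|\log|\zeta|+C|\zeta|
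 \qquad(0<|\zeta|\le1/2).
\]
Average over a circle of sufficiently small absolute radius. This gives
$u(0)\le-\kappa$, which implies the assertion.
\end{proof}

\section{Proof of Theorem B: small coefficients}

By \eqref{eq:PT}, a level $1\le r<m/2$ contributes at most $\e^{-L^3/2}D_r^2$ to the
sum, since $q_m-q_r\ge1/(m+1)$. These levels and the constant term may therefore be
ignored. Let $Z$ be the sum of $|\widehat f(s)|^{q_m}$ over the sets with
$|s|\ge m/2$ and $t(s)\ge L^3$. We may assume $Z\ge1$.

\smallskip\noindent\emph{Step 1: the sample.}
Choose $S$ among these sets with probability $|\widehat f(s)|^{q_m}/Z$. Put
$c=\lfloor t(S)\rfloor$, and let $\varpi_c$ be the probability of the value $c$. Then
\[
 H(S)=m\,\E t(S)+\log Z\ge m\,\E c.
\]
Set $k_j=2^{-j}m$, and choose $n$ with $k:=k_n\in[L,2L)$. Let $A_0=[N]$. Given $S$ and
$A_0,\ldots,A_j$, choose $A_{j+1}$ uniformly among the subsets of $A_j$ satisfying
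\[
 \bigl||S\cap A_{j+1}|-\tfrac12|S\cap A_j|\bigr|\le k_j^{2/3}.
\]
For large $m$,
\[
 k_j/3\le|S\cap A_j|\le4k_j/3,\qquad \E\bigl[|S\cap A_j|\bigm|S\bigr]\le k_j.
\]
By Chebyshev's inequality, the $j$th restriction excludes a proportion at most
$k_j^{-1/3}$ of the subsets. Thus the law of $(A_j)$ given $S$ is at most twice the
law $Q$ of unrestricted halving.

At stage $j=0,\ldots,n-1$, fix the coordinates of $A_j\setminus A_{j+1}$ in increasing
order. Call $l$ exceptional if $p_l>\e^{-c/2}$. Conditionally on $c$, the initial pair
$((A_j),S)$ is a sample with constant weight
\begin{equation}\label{eq:classweight}
 \log\frac{2\e^{c+1}}{Z\varpi_c}\le\xi_c:=c+2+\log\frac1{\varpi_c}.
\end{equation}

\smallskip\noindent\emph{Step 2: exceptional coordinates.}
In this step all entropies and expectations are conditional on $c$. Put
$\Lambda_c=L^2+\log(1/\varpi_c)$ and
\[
 h_j=H(S\cap A_j\mid A_0,\ldots,A_j,X_{A_j^c}).
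\]
We have $h_0\ge m(c-\Lambda_c)$. By \eqref{eq:halving} and
Lemma~\ref{lem:fix}(b),(c), $h_{j+1}\ge h_j/2-C(k_j+\xi_c)$. Hence
\begin{equation}\label{eq:Blower}
 h_j\ge k_j(c-C\Lambda_c)-C\xi_c.
\end{equation}

Let $N_j(c)$ be the expected number of exceptional elements of $S$ fixed at stage $j$,
and let $T$ be the set of the other elements of $S$ fixed at that stage. Write
$\omega_j=(A_0,\ldots,A_{j+1},X_{A_j^c})$, and let $\gamma(\cdot\mid\omega_j)$ be the
conditional law of $T$. For each set $T_0$, apply Lemma~\ref{lem:fix}(a) with
$\chi_l(\sigma)=\sigma/p_l$ for $l\in T_0$, with $\chi_l=1$ otherwise, and with
$\phi=\gamma(T_0\mid\omega_j)$. Summing over $T_0$ gives
$\E[\gamma(T\mid\omega_j)\prod_{l\in T}p_l^{-1}]\le\e^{\xi_c}$. Therefore
\[
 \E\sum_{l\in T}\log\frac1{p_l}\le H(T\mid\omega_j)+\xi_c.
\]
Now use Lemma~\ref{lem:fix}(d) with $\pi_l=0$, and bound $H(T\mid\omega_j)$ and
$h_{j+1}$ by Lemma~\ref{lem:rough}. We obtain
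\[
 h_j\le\xi_c\bigl(k_j-N_j(c)\bigr)+\frac c2N_j(c)+C(k_jL^2+\xi_c).
\]
Comparison with \eqref{eq:Blower} gives $N_j(c)\le C(k_j\Lambda_c/c+1)$. Since
$c\ge L^3-1$ and $\varpi_c\log(1/\varpi_c)\le2\varpi_c\log c+c^{-2}$, it follows that
\begin{equation}\label{eq:Bexceptional}
 \sum_{j<n}\frac1{k_j}\sum_c\varpi_cN_j(c)\le C.
\end{equation}

\smallskip\noindent\emph{Step 3: deformation.}
We no longer condition on $c$. For a coordinate fixed at stage $j$, put
$b_l=48(\one_{l\text{ exceptional}}+\lambda_0)/k_j\le1$, and set
\[
 g=\sum_lb_l(p_l/2-\sigma_l).
\]
By \eqref{eq:Bexceptional}, $\E\sum_lb_l\sigma_l\le C$. Alternating \eqref{eq:halving}
with Lemma~\ref{lem:fix}(c) gives, for $0\le\lambda\le\lambda_0$,
\begin{equation}\label{eq:Bentropy}
 H\bigl(S\cap A_n\mid(A_j),Y^\lambda\bigr)
 \ge k\,\E c-\frac k{12}\E\sum_lb_lp_l-C.
\end{equation}

Let $f_s(x)$ be the coefficient of $z^s$, $s\subset A_n$, after $x$ is substituted
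outside $A_n$. By \eqref{eq:PT}, for every real $x$,
\begin{equation}\label{eq:Bbottom}
 \sum_{k/3\le|s|\le4k/3}|f_s(x)|^{q_{|s|}}\le B:=L^C.
\end{equation}
Put
\[
 r=|S\cap A_n|,\qquad \psi(\lambda)=\log|f_{S\cap A_n}(Y^\lambda)|^2,\qquad
 y=-\frac{\psi(1)}{r+1}.
\]
By Gibbs' inequality and \eqref{eq:Bbottom}, the left side of \eqref{eq:Bentropy} is at
most $\log B-\E[\frac r{r+1}\psi(\lambda)]$. The polynomial $f_s$ has degree at most $m$
and is bounded by one on the torus, while $|d_l|\le2\e^{-c/4}$. Hence
\[
 \psi(\lambda)\le4m\e^{-c/4}|\operatorname{Im}\lambda|\le1
 \qquad(|\lambda|\le\e^{c/8}).
\]
Apply Lemma~\ref{lem:extension} to each realization. Since $\mathfrak h$ does not
depend on $c$, we may take expectations. Using $k/3\le r\le4k/3$ and
$\E[rc]\le k\E c$, we find
\begin{equation}\label{eq:Bmain}
 \E\bigl[r(y-c+g/2)\bigr]\ge-Ck\log L\,\Bigl(1+\E\frac yc\Bigr).
\end{equation}

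\smallskip\noindent\emph{Step 4: summation over $c$.}
Let $\zeta=y-c+\log(Z/B)$. Define $\vartheta(u)=1+u$ for $u\ge0$ and
$\vartheta(u)=\e^{2u}$ for $u<0$. Both $\zeta_+$ and $(\zeta+g/2)_+$ are at most
$(1+\e^g)\vartheta(\zeta)$. For each $c$, apply Lemma~\ref{lem:fix}(a) with the weight
on the left of \eqref{eq:classweight}, once with $\chi_l=1$ and once with
\eqref{eq:factor}. For fixed $y$,
\[
 \sum_{c\in\mathbb Z}\frac{\e^c}Z\,\vartheta\bigl(y-c+\log(Z/B)\bigr)\le\frac{C\e^y}B.
\]
Also $\e^y|f_s(x)|^2=|f_s(x)|^{q_{|s|}}$ when $y$ is evaluated at $(s,x)$. Thus
\eqref{eq:Bbottom} gives $\E[(1+\e^g)\vartheta(\zeta)]\le C$. In particular,
$\E\zeta_+\le C$, so $\E(y/c)\le C$. Now \eqref{eq:Bmain} yields
\[
 \E r\cdot\log(Z/B)\le\E\bigl[r(\zeta+g/2)\bigr]+Ck\log L\le Ck\log L.
\]
Therefore $Z\le L^C$. \qed

\section{Degree reduction through long windows}

Put $M^*=\max_{1\le r\le m}M_r$. For an integer $t$, let
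\[
 w_t:=\sum_{s:\ t\le t(s)<t+1}|\widehat f(s)|^2.
\]

\begin{proposition}\label{prop:middle}
There are absolute constants $C_0,C$ such that, for large $m$, every multi-affine $f$
of degree at most $m$ with $\|f\|_\infty\le1$ satisfies
\[
 w_t\le\e^{-t+C\Delta}\qquad\text{whenever}\qquad
 \max\{C_0\Delta,\log M^*\}\le t\le L^3.
\]
\end{proposition}

The proof occupies this section. We may assume $D:=\log(1/w_t)\le t$. Choose $S$ from
the class defining $w_t$, with probability $|\widehat f(s)|^2/w_t$. This is a sample
with weight $D$. It takes at most $\e^{(t+1)(m+1)}$ values, and $H(S)\ge tm$.

\subsection{The construction}

Write $\lfloor\log_2(m/L^{10})\rfloor$ as a sum of integers in $[\Delta,2\Delta]$. These
are the lengths of the \emph{windows}, of which there are $O(L/\Delta)$. The random sets
chosen in step (2) below are called \emph{labels}. They are independent of $S$.

At the start of a window we have the following objects:
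\begin{itemize}[leftmargin=*]
\item a set $A$ of free variables, containing each coordinate independently with
probability $k/m$, and values $X$ for the other variables;
\item a multi-affine polynomial of degree at most $m$ and norm at most one, depending
on the earlier labels and still denoted by $f$;
\item a weight $\xi$ such that $(\omega,S\cap A)$ is a sample for $f(X,\cdot)$, where
$\omega$ consists of the earlier labels and $X$, and $Q$ is the law of the labels
combined with Haar measure;
\item a random set $T\subset S\cap A$.
\end{itemize}
Initially $A=[N]$, $k=m$, $\xi=D$ and $T=S$. A window of length $J$ has five steps.

\begin{enumerate}[leftmargin=*,itemsep=0.4em]
\item Multiply the component of $f$ of degree $r$ in the variables of $A$ by
\[
 \mathfrak m(r)=\tfrac12\bigl(1-\tfrac r{2k}\bigr)_++2^{-r-2},
\]
and add $2\log(1/\mathfrak m(|S\cap A|))$ to $\xi$.

\item Put each element of $A$ in a set $K$ independently with probability $2^{-J}$. Let
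$A_0=A\setminus K$, and let $A_{j+1}$ be a uniformly random subset of $A_j$ for $j<J$.
Thus $A_j$ has density $k_j/m$, where $k_j=2^{-j}(1-2^{-J})k$.

\item Let
\[
 V=\bigl\{l\in A_0:\PP(l\in S\mid\text{labels},S\cap K)\ge\e^{-t/2}\bigr\},
\]
and fix the coordinates of $V\setminus A_J$.

\item Put $U_j=A_j\setminus V$. At stage $j=0,\ldots,J-1$, fix the coordinates of
$U_j\setminus U_{j+1}$. Call $l$ exceptional if $p_l>\e^{-\varepsilon t/2}$, where
$\varepsilon:=\kappa/8$.

\item Fix the coordinates of $K$. Start the next window with $A'=A_J$, $k'=k_J$ and
$T'=T\cap U_J$, and denote its data by $\omega'$.
\end{enumerate}

Within each set, coordinates are fixed in increasing order. Step (1) keeps the norm at
most one. The increment of $\xi$ has bounded second moment, since $\mathfrak m(r)\ge1/8$
for $r\le3k/2$ and $|S\cap A|$ has binomial tails. Taking $C_0$ large, we therefore have
throughout
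\begin{equation}\label{eq:weight}
 \|\xi-D\|_{L^2}\le C\Delta,\qquad \E\xi\le2t,\qquad
 k_J\ge L^{10}/2,\qquad J\le t\le2^J.
\end{equation}
The order in steps (3) and (4) depends on $S$ only through $S\cap K$, so
Lemma~\ref{lem:fix} applies. After step (4) the free set is $A_J\cup K$, whatever $V$
is, and we again have a sample in the sense of \eqref{eq:sample}. By
Lemma~\ref{lem:fix}(b),(c), conditioning on newly drawn values inside $A_j$ costs at most
$Ck_j$ in entropy. For values inside $K$ the cost is at most $Ck_J$.

Put $K^+=K\cup(V\cap A_J)$. Let $\G$ consist of $S\cap K^+$ and all labels up to the end
of the window. Let $\F_j$ consist of $\G$ and all values drawn before stage $j$, including
those from earlier windows. Before stage $j$, no use has been made of the finer labels
of the coordinates in $U_j$. Given everything else at that time,
$U_{j+1},U_{j+2},\ldots$ is therefore a sequence of independent halvings of $U_j$. Thus
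\eqref{eq:halving} applies at each stage, and the unused labels in $\G$ have no effect on
it.

\subsection{Preparatory estimates}

\begin{lemma}\label{lem:apriori}
Let $R$ be a random set of density $b/m$, with independent coordinates and independent of
$S$, where $b\ge L^9$. Suppose that $(\omega,S\cap R)$ is a sample for polynomials of
degree at most $m$ in the variables of $R$, that $\omega$ determines $R$, and that
$\E\xi\le2t$. Then
\[
 H(S\cap R\mid\omega)\le\E\log|\widehat{f_\omega}(S\cap R)|^{-2}\le Ctb.
\]
\end{lemma}

\begin{proof}
Write $\ell=\log|\widehat{f_\omega}(S\cap R)|^{-2}$. The first inequality is Gibbs'. Let
$d=\min\{m,\lceil4b\rceil\}$. Applying the definition of $M_d$ to a Fej\'er mean gives
$\sum_{|s|\le2b}|\widehat{f_\omega}(s)|^{q_d}\le(2M^*)^2$. If
$\mathcal A=\{|S\cap R|\le2b\}$, then \eqref{eq:sample} gives
$\E[\one_{\mathcal A}\e^{\ell/(d+1)-\xi}]\le(2M^*)^2$. Since $\log M^*\le t$, Jensen's
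inequality yields $\E[\ell\one_{\mathcal A}]\le Ctb$. The complement of $\mathcal A$ has
probability at most $\e^{-b/3}$, so
\[
 H(S\cap R\mid\omega)\le\log2+Ctb+\e^{-b/3}(t+1)(m+1)\le Ctb.
\]
Finally, the relative entropy bound following \eqref{eq:sample} gives
$\E\ell\le H(S\cap R\mid\omega)+\E\xi$.
\end{proof}

Put $h_j=H(S\cap U_j\mid\F_j)$. The lemma with $R=A_J\cup K$ gives $h_J\le Ctk_J$. Since
$h_{j+1}\ge h_j/2-Ck_j$ and $J\le t$,
\begin{equation}\label{eq:hj}
 h_j\le Ctk_j\qquad(0\le j\le J).
\end{equation}
We may also fix all of $A\setminus K$ in an auxiliary experiment and apply the lemma with
$R=K$. This gives
\begin{equation}\label{eq:context}
 H(S\cap K\mid\omega,K)\le Ct2^{-J}k+Ck\le Ck.
\end{equation}

For a multi-affine polynomial $P$ and a set $R$ of its variables, define
\[
 F_R[P]=\sum_{s\supset R}2^{-|s|}|\widehat P(s)|^2,
 \qquad\text{so that}\qquad \sum_RF_R[P]=\|P\|_2^2.
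\]
Let $g$ be the coefficient of $z^{S\cap K^+}$ in the expansion of $f$ in the variables of
$K^+$. It is determined by $\G$ and has norm at most one. Let $g_j(x)$ be the polynomial
in the variables of $U_j$ obtained by substituting $x$ for all the other variables of $g$.

\begin{lemma}\label{lem:likelihood}
Let $j\le J-\log_2t$, and let $R$ be a random subset of $S\cap U_j$. Then
\begin{align}
 \E\log\frac1{F_R[g_j(X)]}&\le H(R\mid\F_j)+Ck_j,\label{eq:likelihood}\\
 \kappa H(R\mid\G)&\le H(R\mid\F_j)+Ck_j.\label{eq:survives}
\end{align}
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:fix}(a), and compare the conditional law of $R$ with the uniform law on
the subsets of $S\cap U_j$. It follows that the law of $(\G,R,X)$ has relative entropy at
most $\E\xi+k_j\le2k_j$ with respect to the following measure of mass at most one: the
labels have their usual law, and $(S\cap K^+,R,x)$ has density $F_R[g_j(x)]$.

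Apply the chain rule, conditioning on $(\G,X)$. With $e_j=\E\log\|g_j(X)\|_2^{-2}$, we get
\[
 \E\log\frac1{F_R[g_j(X)]}\le H(R\mid\F_j)+e_j+2k_j.
\]
Lemma~\ref{lem:apriori} for the set $A_J\cup K$ gives $e_J\le Ctk_J\le Ck_j$. The function
$\|g_j\|_2^2$ is the Haar average of $\|g_J\|_2^2$ over the variables in
$U_j\setminus U_J$. Hence the variational inequality and Lemma~\ref{lem:fix}(b),(c) give
$e_j-e_J\le Ck_j$. This proves \eqref{eq:likelihood}.

Now condition instead on $(\G,R)$. On average, the conditional law of $X$ has relative
entropy at most $2k_j$ with respect to the normalization of $F_R[g_j(x)]\,dx$. This
density is the squared norm of a Hilbert-valued multi-affine polynomial, and it is at most
one. Lemma~\ref{lem:survival} and Gibbs' inequality give
\[
 \E\log\frac1{F_R[g_j(X)]}
 \ge\kappa\,\E\log\frac1{\int F_R[g_j(x)]\,dx}-4k_j
 \ge\kappa H(R\mid\G)-4k_j.
\]
Combine this with \eqref{eq:likelihood}.
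\end{proof}

We next record what the deformation gives. Apply \eqref{eq:deformation} to any group of
stages in step (4), leaving all other values unchanged. For
$|\lambda|\le\e^{\varepsilon t/8}$, the imaginary parts of the deformed angles are at most
$2\e^{-\varepsilon t/8}\le2^{-J}$ in absolute value, provided $C_0$ is large. By step (1),
the modulus of $f$ at these points, with the free variables on the torus, is at most
\[
 \sum_r\mathfrak m(r)\exp(2^{-J}r)\le Ck\exp(2^{1-J}k)\le\e^{Ck_J}.
\]
Let $F$ be any of the functions $F_R[g_j(\cdot)]$, or the analogous function formed from
$f$ itself. Then $\log F(Y^\lambda)$ is subharmonic and is at most $Ck_J$ on this disc.
Lemma~\ref{lem:extension} shows that, for $j\le J$,
\begin{equation}\label{eq:remez}
 \E\log\frac1{F(X)}\le Ctk_j
 \quad\Longrightarrow\quad
 \int\E\log\frac1{F(Y^\lambda)}\,d\mathfrak h(\lambda)
 \le\E\log\frac1{F(X)}+Ck_j\log L.
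\end{equation}

\subsection{Counting exceptional coordinates}

Let $\varphi(u)=\min\{tu/2,\,u\log(1/u)\}$, a concave function on $[0,1]$. If $R_p$ is a
random set of density $p$, independent of $S$, put
\[
 \Phi(p)=\sum_l\E\,\varphi\bigl(\PP(l\in S\mid R_p,\ S\cap R_p\setminus\{l\})\bigr).
\]
By Jensen's inequality, $\Phi$ is nonincreasing, and $0\le\Phi\le tm/2$. To the current
window associate
\[
 \alpha=\frac4{tm}\Bigl(\Phi\bigl(2^{-J}k/m\bigr)-\Phi(k/m)\Bigr).
\]
Since $k'\le2^{-J}k$, the sum of these numbers over all windows is at most $2$.

\begin{lemma}\label{lem:exceptional}
Let $n_jk_j$ be the expected number of exceptional elements of $S$ fixed at stage $j$. Then
\[
 \sum_{j<J}n_j\le C\log L+CJ\alpha.
\]
\end{lemma}

\begin{proof}
Choose an integer $r$ with $t/(2C_1)<2^r\le t/C_1$, where the large absolute constant $C_1$
will be specified at the end. Until then, $C$ does not depend on $C_1$. Since $n_j\le1$, it
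is enough to consider $j\le J-r-\log_2t$. Put
\[
 h_j^*=H(S\cap U_{j+r}\mid\F_j).
\]
By \eqref{eq:hj}, $h_j^*\le h_{j+r}+Ck_j\le CC_1k_j$. Define
\begin{align*}
 \pi_l^1&=\PP\bigl(l\in S\mid\G,\ S\cap U_j\cap[1,l)\bigr)&&(l\in U_j),\\
 \pi_l&=\PP\bigl(l\in S\mid\F_j,\ S\cap U_{j+r}\bigr)&&(l\in U_j\setminus U_{j+1}).
\end{align*}
The first prediction does not use the values $X$, whereas the second does. We divide the
exceptional elements into three groups.

\smallskip\noindent\emph{Step 1: elements with $\pi_l^1>\e^{-t/4}$.}
For $l\in A_j$, let $\pi_l^0$ and $\pi_l^2$ be the conditional probabilities of $l\in S$
given the labels and, respectively, $S\cap K$ and $S\cap A\setminus\{l\}$. When $l\in U_j$,
the conditionings defining $\pi_l^0,\pi_l^1,\pi_l^2$ increase, and
$\varphi(\pi_l^0)=t\pi_l^0/2$. Jensen's inequality gives
\begin{align*}
 \frac t4\,\E\sum_{l\in U_j}\pi_l^1\one_{\pi_l^1>\e^{-t/4}}
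 &\le\E\sum_{l\in U_j}\Bigl(\frac t2\pi_l^1-\varphi(\pi_l^1)\Bigr)\\
 &\le\E\sum_{l\in A_j}\bigl(\varphi(\pi_l^0)-\varphi(\pi_l^2)\bigr)
 =\frac t4\,\alpha k_j.
\end{align*}
The expected size of the first group is at most $\alpha k_j$.

\smallskip\noindent\emph{Step 2: elements predicted with the help of $X$.}
Let $R$ consist of the $l\in S\cap U_j\setminus U_{j+1}$ for which
$\pi_l^1\le\e^{-t/4}$ and $\pi_l\ge\e^{-\varepsilon t}$. Successive conditioning shows that
$\PP(R=R_0\mid\G)\le\e^{-t|R_0|/4}$ for every set $R_0$. Hence
\[
 H(R\mid\G)\ge\frac t4\E|R|.
\]
On the other hand, the expected number of coordinates with $\pi_l\ge\e^{-\varepsilon t}$ is
at most $\e^{\varepsilon t}k_j$. By \eqref{eq:container},
\[
 H(R\mid\F_j)\le h_j^*+\varepsilon t\,\E|R|+k_j.
\]
Since $\kappa/4=2\varepsilon$, inequality \eqref{eq:survives} gives $\E|R|\le CC_1k_j/t$.

\smallskip\noindent\emph{Step 3: the remaining elements.}
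Let $n_j'k_j$ be the expected number of exceptional elements of $S$ at stage $j$ with
$\pi_l<\e^{-\varepsilon t}$. For such an element,
$\log(1/(\pi_l+p_l))\le\log(1/\pi_l)-\varepsilon t/2$. Lemma~\ref{lem:fix}(d) therefore gives
\[
 h_j\le h_{j+1}+\E\sum_{l\in U_j\setminus U_{j+1}}\pi_l\log\frac1{\pi_l}
 -\frac{\varepsilon t}2n_j'k_j+Ck_j.
\]
By \eqref{eq:halving}, $h_{j+1}\le H(S\cap U_{j+1}\mid\F_j)\le2^{r-1}h_j^*$. The sum obeys
the same bound. Indeed, consider the entropy of $\sigma_l$ given the earlier data and
$S\cap U_{j+r}\setminus\{l\}$. It does not depend on the unused label of $l$. A coordinate
of $U_j$ lies in $U_j\setminus U_{j+1}$ with probability $1/2$, and in $U_{j+r}$ with
probability $2^{-r}$. By the chain rule, the sum of these entropies over $l\in U_{j+r}$
has mean at most $h_j^*$. We conclude that
\begin{equation}\label{eq:slack}
 \frac{\varepsilon t}2n_j'\le\frac{h_j^*}{k_{j+r}}-\frac{h_j}{k_j}+C.
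\end{equation}

Deform the values of stages $j,\ldots,j+r-1$, and let
$F=F_{S\cap U_{j+r}}[g_{j+r}(\cdot)]$. Since $\lambda_02^r\le1$, Lemma~\ref{lem:fix}(b),(c)
and Gibbs' inequality give, for $0\le\lambda\le\lambda_0$,
\[
 h_j^*\le\E\log\frac1{F(Y^\lambda)}+4\sum_{i<r}n_{j+i}k_{j+i}+Ck_{j+r}.
\]
Integrate against $\mathfrak h$, and use \eqref{eq:likelihood}, \eqref{eq:hj} and
\eqref{eq:remez}. Then \eqref{eq:slack} becomes
\begin{equation}\label{eq:telescope}
 \frac{\varepsilon t}2n_j'
 \le\frac{h_{j+r}}{k_{j+r}}-\frac{h_j}{k_j}+C\log L+2^{r+2}\sum_{i<r}2^{-i}n_{j+i}.
\end{equation}

\smallskip\noindent\emph{Step 4: absorption.}
Sum \eqref{eq:telescope} over $j$. By \eqref{eq:hj}, the differences telescope to at most
$Crt$. Add Steps 1 and 2 and the $O(\log L)$ omitted stages. Since $J\le t$ and
$r\le C\log L$,
\[
 \sum_{j<J}n_j\le J\alpha+CC_1+C\log L+\frac{16}{\varepsilon C_1}\sum_{j<J}n_j.
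\]
Take $C_1=32/\varepsilon$.
\end{proof}

\subsection{The cost of one window and iteration}

Define the potential
\[
 \Xi=\frac1k\Bigl(H(T\mid\omega)-\frac t2\,\E|T|\Bigr),
\]
and let $\Xi'$ be its value after the window.

\begin{lemma}\label{lem:window}
One has $\Xi'\ge\Xi-C\log L-CJ\alpha$.
\end{lemma}

\begin{proof}
We first account for step (3). Since $\E|V|\le\e^{t/2}k$, inequality \eqref{eq:container}
bounds the entropy of $T\cap V$, given the labels and $S\cap K$, by
$\frac t2\E|T\cap V|+k$. In the same way, the entropy of $S\cap V\cap A_J$ is at most
$tk_J/2+k\le2k$. Conditioning on $S\cap K$ costs at most $Ck$ by \eqref{eq:context}, after
which $T\cap K$ has entropy at most $k$. Conditioning on the values drawn in step (3) also
costs at most $Ck$. Thus
\begin{equation}\label{eq:start}
 H(T\cap U_0\mid\F_0)\ge H(T\mid\omega)-\frac t2\E|T\cap V|-Ck.
\end{equation}

Now deform all the values of step (4). At each stage, apply \eqref{eq:halving} and then
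condition on the deformed values. By Lemma~\ref{lem:fix}(b),(c), for
$0\le\lambda\le\lambda_0$,
\begin{equation}\label{eq:descent}
 \frac{H(T'\mid\F_0,Y^\lambda)}{k_J}
 \ge\frac{H(T\cap U_0\mid\F_0)}{k_0}-C\sum_{j<J}\Bigl(n_j+\lambda_0+\frac t{k_j}\Bigr).
\end{equation}
By Lemma~\ref{lem:exceptional}, the sum is at most $C\log L+CJ\alpha$.

Let $F(x)=F_{T'}[f(x,\cdot)]$, the free variables being $A_J\cup K$. Gibbs' inequality gives
\[
 H(T'\mid\F_0,Y^\lambda)\le\E\log(1/F(Y^\lambda)).
\]
Lemma~\ref{lem:apriori} gives $\E\log(1/F(X))\le Ctk_J$, so \eqref{eq:remez} applies. As in
Lemma~\ref{lem:likelihood}, the law of the labels, $T'$ and $X$ has relative entropy at most
$Ck_J$ with respect to the measure with density $F$. Consequently,
\[
 \E\log\frac1{F(X)}\le H(T'\mid\text{labels},X)+Ck_J\le H(T'\mid\omega')+Ck_J,
\]
where the last inequality accounts for step (5). Combining these estimates with
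\eqref{eq:start} and \eqref{eq:descent}, and using $k_0\le k$, we obtain
\[
 \frac{H(T'\mid\omega')}{k'}
 \ge\frac{H(T\mid\omega)}k-\frac t2\,\frac{\E|T\cap V|}k-C\log L-CJ\alpha.
\]
Finally, $\E|T'|/k'=\E|T|/k-\E|T\cap V|/k_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:middle}]
Initially $\Xi\ge t/2$. There are $O(L/\Delta)$ windows, each has length at most $2\Delta$,
and their numbers $\alpha$ sum to at most $2$. At the end, therefore,
\[
 \Xi\ge\frac t2-C\frac{L\log L}\Delta-C\Delta\ge\frac t2-C\Delta.
\]
The final value of $k$ is comparable to $L^{10}$. On the event $|S\cap A|>2k$, replace the
sample and $T$ by the empty set, and $\xi$ by $\infty$. This preserves \eqref{eq:sample} and
lowers $H(T\mid\omega)$ by at most $\log2+\e^{-k/3}(t+1)(m+1)\le C$.
Lemma~\ref{lem:rough}, \eqref{eq:weight} and the Cauchy--Schwarz inequality give
\[
 H(T\mid\omega)\le D\,\E|T|+C\Delta k.
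\]
Since $\E|T|\le k$, we conclude that
\[
 \frac t2\le\Bigl(D-\frac t2\Bigr)_++C\Delta.
\]
Whether or not $D\ge t/2$, this implies $t-D\le C\Delta$.
\end{proof}

\section{Proof of Theorem A: growth of the constants}

Let $m$ be large, and let $f$ be multi-affine of degree at most $m$ with
$\|f\|_\infty\le1$. Put $t_*=\lceil\max\{C_0\Delta,\log M^*\}\rceil$. We split
$\sum_s|\widehat f(s)|^{q_m}$ according to the value of $t(s)$.

By \eqref{eq:height} and Parseval's identity, the coefficients with $t(s)<t_*$ contribute
at most $\e^{t_*}$. By Proposition~\ref{prop:middle}, those with $t_*\le t(s)<L^3$ contribute
at most $L^3\e^{C\Delta}$. By Theorem~\ref{thm:B}, the others contribute at most $L^C$. Hence
\[
 M_m^{q_m}\le\e M^*+\e^{C\Delta}.
\]
If $M^*=M_m$, then $q_m\ge3/2$ implies $M_m\le\e^{C\Delta}$. Otherwise
$M_m\le\max_{r<m}M_r$. Since $\Delta$ increases with $m$, the theorem follows by induction.
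\qed

\section{Proof of Theorem C: multilinear Sidon constants}

Let $\|\mathcal T\|\le1$. There are $n^m$ coefficients, and $1-1/q_m=(m-1)/(2m)$. H\"older's
inequality and Theorem~\ref{thm:A} give the first upper bound.

Suppose that $\log n\ge3L^3$. By Parseval's identity, the coefficients of modulus at least
$\e^{-(m+1)L^3/2}$ have total modulus at most
\[
 \e^{(m+1)L^3/2}\le n^{(m-1)/2}.
\]
For the others, use H\"older's inequality and Theorem~\ref{thm:B}.

The lower bound is the original example of \cite{BH}. The form with coefficients
$\prod_{r<m}\exp(2\pi ij_rj_{r+1}/n)$ is a product of $m-1$ Fourier matrices of norm
$\sqrt n$, separated by diagonal contractions and evaluated between two vectors of Euclidean
norm at most $\sqrt n$. Its norm is therefore at most $n^{(m+1)/2}$, while the moduli of its
coefficients sum to $n^m$. \qed

\end{document}
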